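\documentclass{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem,xspace}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Bid}{\textsc{SampleBid}\xspace}
\newcommand{\Auction}{\textsc{SampleAuction}\xspace}

\title{Subsampling and Santa Claus: A Constant Factor for\\ Restricted Submodular Max-Min Allocation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We carry subsampling, a technique for maximizing one submodular function, over to max-min allocation, where many submodular functions must be large at once.
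Our algorithm, \Auction, is an ascending auction. A player runs greedy on a random sample of the items, stops once it has a small share of the optimum, and may take an item from another player only by multiplying its price.
In the restricted assignment case, \Auction obtains a $(p+O(\sqrt p))$-approximation when every player has its own non-negative submodular valuation and its own $p$-extendible constraint. The leading term is optimal.
For monotone valuations the algorithm can be made deterministic, and without constraints its ratio is $18$.
This gives a constant factor for the restricted submodular Santa Claus problem, for which the best previous ratio known to us is $O(\log\log n)$.
The same auction finds an $18$-relaxed perfect matching in every regular non-uniform bipartite hypergraph, answering a question of Bamas, Garg and Rohwedder.
\end{abstract}

\section{Introduction}\label{sec:intro}

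Submodular functions are the standard model for the value of a bundle of goods that partly substitute for each other. When goods are divided among several players, one may maximize the total value or the value of the worst-off player. The first goal is an instance of constrained submodular maximization and is well understood. The second is the \emph{Santa Claus problem}~\cite{BS06}, whose approximability is open even for linear valuations.

Its most studied special case is \emph{restricted assignment}. There is a common valuation $f$, each player $i$ desires a set $\Gamma_i$ of items, and its value for a bundle $S$ is $f(S\cap\Gamma_i)$. For linear $f$, a long line of work has led to a $(4+\eps)$-approximation~\cite{CM19,DRZ20}. For monotone submodular $f$, Bamas, Garg and Rohwedder~\cite{BGR21} obtained an $O(\log\log n)$-approximation, where $n$ is the number of items, and left a constant factor open. The obstacle is that an item can be a large part of one bundle and a negligible part of another. The linear methods depend on each item having the same weight wherever it is used.

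In this paper, we obtain a constant factor. Our starting point is the work of Harshaw, Kazemi, Feldman and Karbasi~\cite{HKFK}. They showed that a simple algorithm run on a subsample does little harm to an optimal solution, and that the harm it does can be charged to the value it collects. We let every player behave in this way inside an auction. Each player has a \emph{priority} that scales the prices it offers, and the priority grows when the player cannot afford a good bundle. A player who buys takes only a small part of what a full bundle would contain, so it pays little relative to its priority. A player who cannot buy certifies that every full bundle is expensive relative to its priority. Together these two facts keep the priorities bounded, and so the auction ends with everyone served.

The result goes well beyond the model of~\cite{BGR21}. The players may have different valuations, provided that they agree on the values of the single items they can use. The valuations need not be monotone, and each player may have its own $p$-extendible constraint. In this generality \Auction has ratio $p+O(\sqrt p)$, which is nearly the best possible for a single player. Random sampling is what handles non-monotone valuations without raising the leading term. For monotone valuations, stopping early already thins the bundle enough, and the sampling probability can be set to $1$.

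\paragraph{Organization.}
Section~\ref{sec:related} reviews earlier work and the origins of our ingredients, and Section~\ref{sec:prelim} defines the problem. Section~\ref{sec:main} states and proves the results: the bidding procedure is analyzed in Section~\ref{sec:bid} and the auction in Section~\ref{sec:auction}. Section~\ref{sec:conclusion} lists what remains open.

\section{Related Work}\label{sec:related}

Below, $n$ is the number of items and $m$ is the number of players.

For linear valuations and restricted assignment, Bansal and Sviridenko~\cite{BS06} gave an approximation of $O(\log\log m/\log\log\log m)$ by rounding the configuration LP. Feige~\cite{Fei08} proved that this LP has a constant integrality gap, and Haeupler, Saha and Srinivasan~\cite{HSS11} made his proof algorithmic. Asadpour, Feige and Saberi~\cite{AFS12} bounded the gap by $4$ with the alternating trees of Haxell~\cite{Hax95}. Polynomial-time versions of their local search appear in~\cite{AKS17,CM19,DRZ20}, the last two with ratio $4+\eps$, and Haxell and Szab\'o~\cite{HS23} lowered the bound on the gap to $3.534$. It is NP-hard to achieve a ratio below $2$~\cite{BD05}.

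The submodular problem was studied by Goemans et al.~\cite{GHIM09}. Without the restriction, an $n^{\eps}$-approximation is known for linear~\cite{CCK09} and for monotone submodular~\cite{BMR25} valuations. For identical valuations there is a constant factor~\cite{KRGG09}. The work closest to ours is~\cite{BGR21}. It reduces restricted assignment to a matching problem in non-uniform hypergraphs, solves that problem with loss $O(\log\log n)$ using nested random samples of the items and the Lov\'asz Local Lemma, and asks whether the loss can be constant. Table~\ref{tbl:summary} compares these guarantees with ours.

\begin{table}[t]
\centering\small
\begin{tabular}{llll}
\toprule
\textbf{Valuations} & \textbf{Constraint} & \textbf{Ratio} & \textbf{Reference}\\
\midrule
Common, linear & none & $4+\eps$ & \cite{CM19,DRZ20}\\
Common, monotone submodular & none & $O(\log\log n)$ & \cite{BGR21}\\
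\midrule
Individual, monotone submodular & none & $18$ & this paper\\
Individual, monotone submodular & matroid & $21$ & this paper\\
Individual, non-monotone submodular & matroid & $44$ & this paper\\
Individual, non-monotone submodular & $p$-extendible & $p+O(\sqrt p)$ & this paper\\
\bottomrule
\end{tabular}
\caption{Algorithms for max-min allocation with restricted assignment.}
\label{tbl:summary}
\end{table}

Several of our ingredients come from elsewhere. The bidding procedure is the algorithm \textsc{SampleGreedy} of~\cite{FHK17,HKFK} with a price test and a stopping rule added, and its analysis adapts their deferred-sampling argument. Replacing an element only for a multiplicative gain, and measuring elements by their marginal value at insertion, are the devices behind the streaming algorithms of~\cite{Bad11,CK15,CGQ15,HKFK}. Ascending auctions for matchings go back to~\cite{DGS86,Ber88}, and prices derived from an additive lower bound on a valuation were used for welfare maximization in~\cite{DNS10}. The treatment of big items through a transversal matroid follows~\cite{DRZ20}. Our contribution is the system of priorities that combines these pieces into a guarantee for every player.

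\section{Preliminaries}\label{sec:prelim}

Let $\cN$ be the set of items and $P$ the set of players. We write $S+u$ and $S-u$ for adding and removing an element, $f(u\mid S)=f(S+u)-f(S)$, and $w(S)=\sum_{u\in S}w_u$ for a vector $w$. A function $f\colon 2^\cN\to\mathbb{R}_{\ge0}$ is \emph{submodular} if $f(u\mid A)\ge f(u\mid B)$ whenever $A\subseteq B$ and $u\notin B$. It is \emph{monotone} if all these marginal values are non-negative. It is \emph{XOS} if it is a maximum of non-negative linear functions. All valuations satisfy $f(\varnothing)=0$.

A non-empty, down-closed family $\cI\subseteq 2^\cN$ is \emph{$p$-extendible}~\cite{Mes06} if the following holds. Whenever $A\subseteq B\in\cI$, $u\notin B$ and $A+u\in\cI$, there is $Y\subseteq B\setminus A$ with $|Y|\le p$ and $(B\setminus Y)+u\in\cI$. Matroids are $1$-extendible, an intersection of $p$ matroids is $p$-extendible, and the trivial constraint $2^\cN$ is $0$-extendible. We may assume $p\le n$.

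Each player $i$ has a valuation $f_i$ and a $p$-extendible system $\cI_i$, accessed through value and independence oracles. An \emph{allocation} consists of disjoint sets $A_i\in\cI_i$. Its value is $\min_i f_i(A_i)$, and $\OPT$ is the largest value of an allocation. An $\alpha$-approximation is an allocation of value at least $\OPT/\alpha$.

An item $u$ is \emph{eligible} for $i$ if $\{u\}\in\cI_i$ and $f_i(\{u\})>0$. Deleting ineligible items from a feasible bundle never lowers its value. The instance is \emph{restricted} if every item $u$ has a value $v_u$ such that $f_i(\{u\})=v_u$ for every player $i$ for which $u$ is eligible. The model of~\cite{BGR21} is the case $f_i(S)=f(S\cap\Gamma_i)$ and $\cI_i=2^\cN$ with $f$ monotone submodular.

An \emph{$\alpha$-configuration} of player $i$ is a set $C\in\cI_i$ of items eligible for $i$ with $f_i(C)\ge\alpha$. The \emph{configuration LP} at level $\alpha$ has a variable $x_{i,C}\ge0$ for each such pair, and requires
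\[
\sum_C x_{i,C}=1\quad\forall\, i\in P,\qquad\qquad \sum_{i}\sum_{C\ni u}x_{i,C}\le1\quad\forall\, u\in\cN .
\]
It is feasible whenever $\OPT\ge\alpha$. We use it only in the analysis.

\section{Main Results}\label{sec:main}

\Auction has a sampling probability $q$ that depends only on $p$ and on whether the valuations are monotone. Its guarantees are as follows.

\begin{theorem}\label{thm:general}
Let $p\ge1$, $q=1/(p+1)$ and $\delta\in(0,1)$. On restricted instances with non-negative submodular valuations and $p$-extendible constraints, \Auction gives a $(p+O(\sqrt p))$-approximation with probability at least $1-\delta$, in time polynomial in $n$, $m$ and $\log(1/\delta)$. For $p=1$ the ratio is at most $44$.
\end{theorem}

\begin{theorem}\label{thm:monotone}
If the valuations are also monotone, then with $q=1$ the algorithm is deterministic and has ratio $p+O(\sqrt p)$ for $p\ge1$, and at most $21$ for $p=1$. Without constraints its ratio is at most $18$, and it makes $O(mn\log(2m)\log(2n))$ value queries. In that case the integrality gap of the configuration LP is also at most $18$.
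\end{theorem}

The auction itself does not use submodularity, which leads to a third result.

\begin{theorem}\label{thm:xos}
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item Restricted instances with XOS valuations and no constraints have a deterministic polynomial-time $18$-approximation, given demand and XOS oracles.
\item Suppose that each player $i$ is given an explicit family $\cC_i$ of sets of items, of arbitrary sizes, and that there are weights $x_{i,C}\ge0$ with total $1$ at every player and total at most $1$ at every item. Then one can find in polynomial time sets $C_i\in\cC_i$ and disjoint sets $A_i\subseteq C_i$ with $|A_i|\ge\lfloor |C_i|/18\rfloor$.
\end{enumerate}
\end{theorem}

Part (b) covers the regular hypergraphs of~\cite{BGR21}, in which every player has $\ell$ sets and every item lies in at most $\ell$ sets: take $x_{i,C}=1/\ell$. The leading term in Theorem~\ref{thm:general} cannot be improved. Every instance with one player is restricted, and for one player polynomially many queries cannot beat the ratio $p+1/2$~\cite[Theorem 4]{FHK17}.

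As in~\cite{HKFK}, non-monotonicity enters only through the following lemma.

\begin{lemma}[{\cite[Lemma 2.2]{BFNS14}}]\label{lem:bfns}
If $g$ is a non-negative submodular function and a random set $S$ contains each element with probability at most $\mu$, not necessarily independently, then $\E[g(S)]\ge(1-\mu)\,g(\varnothing)$.
\end{lemma}

Until Section~\ref{sec:proofs}, the valuations are scaled so that the goal is to give every player value at least $1$. We assume that every item $u$ is either \emph{big}, meaning $f_i(\{u\})\ge1$ for all players for which it is eligible, or \emph{small}, meaning $f_i(\{u\})<1$ for all of them. A restricted instance has this property at every scale. Let $\cN_i$ be the set of small items eligible for $i$.

Fix a parameter $\kappa>1$. Given thresholds $\theta\in\mathbb{R}_{\ge0}^{\cN}$, a \emph{bid} of player $i$ is a set $S\subseteq\cN_i$ with $S\in\cI_i$, together with positive weights $(w_u)_{u\in S}$, such that
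\begin{enumerate}[label=(B\arabic*),leftmargin=1.5cm]
\item $w_u\ge\theta_u$ for every $u\in S$;
\item $\kappa\le w(S)<\kappa+1$;
\item $f_i(S')\ge w(S')$ for every $S'\subseteq S$.
\end{enumerate}
A player who does not produce a bid \emph{passes}. Given parameters $\alpha$ and $\Lambda$, a pass is \emph{justified} if every $\alpha$-configuration $C\subseteq\cN_i$ of player $i$ has $\theta(C)\ge\Lambda$.

\subsection{Placing a Bid: \Bid}\label{sec:bid}

In this section the player $i$ is fixed, and we write $f$ and $\cI$ for $f_i$ and $\cI_i$. An item $u\notin S$ is \emph{admissible} for $S$ if $S+u\in\cI$, $f(u\mid S)>0$ and $f(u\mid S)\ge\theta_u$. The \emph{best} admissible item in a set is the one of largest marginal value, with ties broken by a fixed order of $\cN$.

\begin{algorithm}[H]
\DontPrintSemicolon
\caption{\Bid$(i,\theta)$}\label{alg:bid}
Let $\cN'$ contain each item of $\cN_i$ independently with probability $q$, and let $S\gets\varnothing$.\;
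\While{$f(S)<\kappa$ and some item of $\cN'$ is admissible for $S$}{
  Let $u$ be the best such item. Set $w_u\gets f(u\mid S)$ and add $u$ to $S$.\;
}
\leIf{$f(S)\ge\kappa$}{\Return $(S,w)$}{pass}
\end{algorithm}

A returned pair is a bid. Property (B1) is part of admissibility. Property (B2) holds because $w(S)=f(S)$ and the last item adds at most $f(\{u\})<1$. For (B3), insert the items of $S'$ in the order in which they entered $S$. By submodularity, each item $u$ adds at least $w_u$.

It remains to show that passes are justified. Fix a set $O\subseteq\cN_i$ with $O\in\cI$. Algorithm~\ref{alg:equiv} postpones the sampling of an item until the greedy rule reaches it. It also maintains a set $R$ of surviving items of $O$, which has no effect on $S$.

\begin{algorithm}[H]
\DontPrintSemicolon
\caption{Deferred-\Bid$(i,\theta)$}\label{alg:equiv}
Let $U\gets\cN_i$, $S\gets\varnothing$, $R\gets O$, and $R_u\gets\varnothing$, $g_u\gets0$ for all $u$.\;
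\While{$f(S)<\kappa$ and some item of $U$ is admissible for $S$}{
  Let $u$ be the best such item. Set $S_u\gets S$ and $g_u\gets f(u\mid S)$.\;
  \eIf{a coin with heads probability $q$ shows heads}{
    \lIf{$u\notin R$}{choose $R_u\subseteq R$ with $|R_u|\le p$ and $(S+u)\cup(R\setminus R_u)\in\cI$.}
    Add $u$ to $S$.\;
  }{
    Let $R_u\gets R\cap\{u\}$.\;
  }
  Remove $u$ from $U$, and remove $R_u+u$ from $R$.\;
}
\lIf{$f(S)<\kappa$}{pass}
\end{algorithm}

We say that the item $u$ picked in an iteration is \emph{considered}.

\begin{lemma}\label{lem:equiv}
Algorithm~\ref{alg:equiv} is well defined, and before and after each iteration $R\subseteq U$ and $S\cup R\in\cI$. Its final set $S$ has the same distribution as that of Algorithm~\ref{alg:bid}.
\end{lemma}
\begin{proof}
Both invariants hold initially. If $u\notin R$ and the coin shows heads, then $p$-extendibility, applied to $S\subseteq S\cup R$ and $u$, provides the set $R_u$. In every other case $S\cup R$ does not grow. The item removed from $U$ is also removed from $R$.

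Now toss one coin per item in advance, and let $\cN'$ be the set of items with heads. In Algorithm~\ref{alg:equiv}, every item of $\cN'\setminus S$ is still in $U$. Hence, as long as $f(S)<\kappa$, the next item added is the best admissible item of $\cN'$, if there is one. Algorithm~\ref{alg:bid} follows the same rule, so the two algorithms add the same items.
\end{proof}

From here on $S$ denotes the final set. Define $Z=\sum_u|R_u|\,g_u$, which is non-negative. The first bound holds for every outcome of the coins.

\begin{lemma}\label{lem:pass}
If Algorithm~\ref{alg:equiv} passes, then $f(S\cup O)\le f(S)+\theta(O)+Z$.
\end{lemma}
\begin{proof}
Consider an item $v\in O\setminus S$.

\emph{Case 1: $v$ is in $R$ at the end.} Then $v\in U$ and $S+v\in\cI$ by Lemma~\ref{lem:equiv}. The loop stopped with $f(S)<\kappa$, so $v$ is not admissible. Since $\theta_v\ge0$, this gives $f(v\mid S)\le\theta_v$.

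\emph{Case 2: $v$ left $R$ when some item $u$ was considered.} As $v\notin S$, we have $v\in R_u$. At the start of that iteration, $v\in U$ and $S_u+v\in\cI$. If $v$ was admissible, then $f(v\mid S_u)\le g_u$ by the choice of $u$. Otherwise $f(v\mid S_u)\le\theta_v$. In both cases submodularity gives $f(v\mid S)\le\theta_v+g_u$.

The lemma follows by summing these bounds in $f(S\cup O)\le f(S)+\sum_{v\in O\setminus S}f(v\mid S)$.
\end{proof}

The next lemma is where the sampling probability is balanced against the constraint.

\begin{lemma}\label{lem:balance}
If $q\ge1/(p+1)$, then $\E[Z]\le p\cdot\E[f(S)]$.
\end{lemma}
\begin{proof}
Condition on the history up to the moment at which $u$ is considered, before its coin is tossed. This fixes $g_u$ and $R$. If $u\in R$, the expected size of $R_u$ is $1-q\le qp$. If $u\notin R$, it is at most $qp$. An item that is never considered has $g_u=0$. Thus $\E[|R_u|\,g_u]\le qp\,\E[g_u]$ for every $u$. Under the same conditioning, $u$ increases $f(S)$ by $g_u$ with probability $q$. Hence $\E[f(S)]=q\sum_u\E[g_u]$.
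\end{proof}

\begin{proposition}\label{prop:bid}
Let $\Lambda>0$.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item If $f$ is monotone, $q=1$ and $\alpha=(p+1)\kappa+\Lambda$, then every pass of \Bid is justified.
\item Let $p\ge1$, $q=1/(p+1)$ and $\alpha=(1+1/p)\big((p+1)\kappa+\Lambda+1\big)$. If a pass would not be justified, then \Bid returns a bid with probability at least $1/(\alpha+p+1)$.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) The algorithm is deterministic. Suppose that it passes, and let $O\subseteq\cN_i$ be an $\alpha$-configuration. Monotonicity and Lemmas~\ref{lem:pass} and~\ref{lem:balance} give
\[
\alpha\le f(S\cup O)\le(p+1)f(S)+\theta(O)<(p+1)\kappa+\theta(O).
\]

(b) Let $O\subseteq\cN_i$ be an $\alpha$-configuration with $\theta(O)<\Lambda$. Let $F$ be the event of a pass, and let $s=1-\Pr[F]$. We may assume $s<1-q$, since $1-q\ge1/2$ and otherwise we are done. Conditioned on $F$, each item lies in $S$ with probability at most $q/(1-s)$. Lemma~\ref{lem:bfns}, applied to $g(T)=f(T\cup O)$, therefore gives
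\[
\E[\mathbf 1_F\cdot f(S\cup O)]\ge(1-s)\Big(1-\frac{q}{1-s}\Big)f(O)\ge(1-q-s)\,\alpha .
\]
On the other hand, $f(S)<\kappa$ on $F$ and $f(S)<\kappa+1$ always, so $\E[f(S)]\le\kappa+s$. Since $f(S)$, $\theta(O)$ and $Z$ are non-negative, Lemmas~\ref{lem:pass} and~\ref{lem:balance} yield
\[
\E[\mathbf 1_F\cdot f(S\cup O)]\le\E[f(S)]+\theta(O)+\E[Z]\le(p+1)(\kappa+s)+\Lambda .
\]
As $(1-q)\alpha=(p+1)\kappa+\Lambda+1$, the two bounds imply $s(\alpha+p+1)\ge1$.
\end{proof}

\subsection{Serving All Players: \Auction}\label{sec:auction}

Besides $\kappa$, the auction has a markup $c\ge2$ and a step size $\eps\in(0,1]$. We define
\begin{equation}\label{eq:params}
\rho=\frac1{(\kappa-1)(c-1)},\qquad
\gamma=\frac{\kappa+1}{1-\rho},\qquad
\Lambda=(1+\eps)^2c\gamma,\qquad
H=\Big(1+\frac1\eps\Big)m,
\end{equation}
and we require $\rho<1$.

A set of players is \emph{matchable} if its members can be given distinct eligible big items. The matchable sets form a transversal matroid. The auction maintains a base $B$ of this matroid, and we write $Q=P\setminus B$. The players of $Q$ compete for the small items. Every item $u$ has a price $\pi_u$, and every player $i$ has a priority $h_i$ and a bundle $A_i$. The weight of a bundle is measured by the weights of the bid that created it.

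\begin{algorithm}[H]
\DontPrintSemicolon
\caption{\Auction}\label{alg:auction}
Let $\pi_u\gets0$ for every item, and $h_i\gets1$, $A_i\gets\varnothing$ for every player. Let $B$ be any base.\;
\While{some player $i\in Q$ has $A_i=\varnothing$}{
  Ask $i$ for a bid with thresholds $\theta_u=c\,\pi_u/h_i$.\;
  \eIf{$i$ returns a bid $(S,w)$}{
    Remove the items of $S$ from all other bundles, and let $A_i\gets S$.\;
    Set $\pi_u\gets h_iw_u$ for every $u\in S$.\;
    \emph{Cancel} every bid whose bundle now has weight below $1$: empty that bundle, but keep the prices of its items.\;
  }{
    Let $h_i\gets(1+\eps)h_i$.\;
    Replace $B$ by a base of largest total priority among $B$ and the bases $B-j+i$, $j\in B$.\;
    \lIf{$h(Q)>H$}{abort.}
  }
}
\Return the bundles $A_i$ for $i\in Q$, and a matching of $B$ to big items.\;
\end{algorithm}

A bid is \emph{standing} from the time it is made until it is cancelled. If the auction returns, then its output is an allocation of value at least $1$. Indeed, each player of $B$ has a big item. Each player of $Q$ has a standing bid, so its bundle is feasible, has weight at least $1$, and has value at least $1$ by (B3).

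We record some properties that hold between iterations, and also when the auction aborts.

\begin{lemma}\label{lem:invariants}
\begin{enumerate}[label=(P\arabic*),leftmargin=1.5cm]
\item Whenever the price of an item is set, the new price is at least $c$ times the old one. In particular, prices never decrease.
\item A player with a standing bid belongs to $Q$, and its priority has not changed since it made that bid.
\item $B$ is a base of maximum total priority.
\end{enumerate}
\end{lemma}
\begin{proof}
(P1) restates (B1). (P2) holds because only a player with an empty bundle raises its priority or enters $B$.

(P3) holds initially, since all priorities are equal. Suppose that it holds for $h$, and that raising the priority of some $i\notin B$ turns $h$ into $h'$. Let $B'$ be any base. If $i\notin B'$, then $h'(B')=h(B')\le h(B)=h'(B)$. If $i\in B'$, the symmetric exchange property of matroids~\cite{Bru69} gives $j\in B\setminus B'$ such that $B-j+i$ and $B'-i+j$ are both bases. Then
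\[
h'(B')=h(B'-i+j)-h_j+h'_i\le h(B)-h_j+h'_i=h'(B-j+i).
\]
So one of the candidates examined by the algorithm has maximum priority under $h'$.
\end{proof}

The analysis compares two bounds on the total price $\pi(\cN)$. The first says that the prices are low, even though cancelled bids leave their prices behind.

\begin{lemma}\label{lem:upper}
$\pi(\cN)\le\gamma\cdot h(Q)$.
\end{lemma}
\begin{proof}
Call $h_i\,w(S)$ the \emph{payment} of a bid $(S,w)$ made by player $i$ at priority $h_i$. Let $X$ be the sum of the payments of all bids so far. Let $Y$ be the sum of all the old prices that these bids have overwritten. Then $\pi(\cN)=X-Y$. By (P1) we have $X\ge cY$, and hence
\begin{equation}\label{eq:Y}
Y\le\frac{\pi(\cN)}{c-1}.
\end{equation}

By (P2) and (B2), the payments of the standing bids sum to at most $(\kappa+1)\,h(Q)$.

Now consider a cancelled bid $(S,w)$ that was made at priority $h_i$. The items taken from its bundle by other bids have weight more than $w(S)-1$, which is at least $(1-1/\kappa)\,w(S)$ by (B2). When such an item $u$ was taken, the price $h_iw_u$ set by this bid was overwritten. So the payment of the bid is at most $\kappa/(\kappa-1)$ times the sum of these terms of $Y$. Each term of $Y$ is a price set by at most one bid. Hence the payments of all cancelled bids sum to at most $\frac{\kappa}{\kappa-1}Y$.

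Together with~\eqref{eq:Y}, this gives
\[
\pi(\cN)=X-Y\le(\kappa+1)\,h(Q)+\frac{Y}{\kappa-1}\le(\kappa+1)\,h(Q)+\rho\,\pi(\cN).
\]
Rearranging proves the lemma.
\end{proof}

The second bound says that high priorities force high prices.

\begin{lemma}\label{lem:lower}
If the configuration LP is feasible at level $\alpha$ and all passes so far were justified, then $\pi(\cN)\ge(1+\eps)\,\gamma\cdot(h(Q)-m)$.
\end{lemma}
\begin{proof}
Let $x$ be a feasible solution. Let $y_i=\sum_{C\subseteq\cN_i}x_{i,C}$ be the mass of player $i$ on configurations without big items.

For each remaining configuration $C$ of $i$, choose a big item $u\in C$ and add $x_{i,C}$ to the edge $(i,u)$. This defines a fractional matching between players and big items in which $i$ has degree $1-y_i$. A fractional bipartite matching is a convex combination of matchings, and by (P3) the players covered by any matching have total priority at most $h(B)$. Thus $\sum_ih_i(1-y_i)\le h(B)$, that is,
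\begin{equation}\label{eq:dual}
\sum_{i\in P}h_iy_i\ge h(Q).
\end{equation}

Next, let $C\subseteq\cN_i$ be an $\alpha$-configuration of player $i$. If $h_i>1$, then $i$ last passed at priority $h_i/(1+\eps)$. That pass was justified and prices have not decreased since, so
\[
\pi(C)\ge\frac{\Lambda}{c}\cdot\frac{h_i}{1+\eps}=(1+\eps)\,\gamma\,h_i .
\]
Therefore $\pi(C)\ge(1+\eps)\,\gamma\,(h_i-1)$, and this weaker bound is also true when $h_i=1$. The item constraints of the LP now give
\[
\pi(\cN)\ge\sum_{i\in P}\sum_{C\subseteq\cN_i}x_{i,C}\,\pi(C)\ge(1+\eps)\,\gamma\sum_{i\in P}y_i(h_i-1).
\]
The lemma follows from~\eqref{eq:dual} and $\sum_iy_i\le m$.
\end{proof}

\begin{proposition}\label{prop:auction}
On every input, \Auction performs at most $K=m(1+\log_{1+\eps}H)+2\gamma H$ iterations. If the configuration LP is feasible at level $\alpha$ and all passes are justified, then it returns an allocation of value at least $1$.
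\end{proposition}
\begin{proof}
Every iteration starts with $h(Q)\le H$, since $h(Q)\le m$ initially and $h(Q)$ changes only after a pass. A player who passes is in $Q$, so its priority is at most $H$. Hence each player passes at most $1+\log_{1+\eps}H$ times. By (P1) and (B2), each bid increases $\pi(\cN)$ by at least $(1-1/c)\kappa\ge1/2$. After a bid we still have $h(Q)\le H$, so $\pi(\cN)\le\gamma H$ by Lemma~\ref{lem:upper}. Hence there are at most $2\gamma H$ bids.

Under the stated assumptions, Lemmas~\ref{lem:upper} and~\ref{lem:lower} give $(1+\eps)(h(Q)-m)\le h(Q)$ at every abort test. This is equivalent to $h(Q)\le H$, so the auction never aborts.
\end{proof}

\subsubsection{Proof of Theorems~\ref{thm:general} and~\ref{thm:monotone}.}\label{sec:proofs}

We first find the right scale. Let $v^*$ be the largest item value such that all players can be matched to distinct eligible items of value at least $v^*$. If no such matching exists, then $\OPT=0$. Otherwise $v^*\le\OPT\le nv^*$. The upper bound holds because, by subadditivity, every optimal bundle contains an item of value at least $\OPT/n$.

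For $t=0,1,\dots,\lceil\log_{1+\eps}n\rceil$, we divide the valuations by $\tau_t=v^*(1+\eps)^t/\alpha$ and run \Auction. We output the allocation of the largest $t$ whose run does not abort, or the empty allocation if there is none. Some $t$ satisfies $\OPT/(1+\eps)<\alpha\tau_t\le\OPT$, and at that scale the configuration LP is feasible at level $\alpha$. If all passes of that run are justified, then Proposition~\ref{prop:auction} shows that the output is a $(1+\eps)\alpha$-approximation.

For monotone valuations, take $\alpha$ as in Proposition~\ref{prop:bid}(a). Every pass is then justified. For general valuations, take $\alpha$ as in Proposition~\ref{prop:bid}(b). A player asked for a bid makes $\lceil(\alpha+p+1)\ln(K/\delta)\rceil$ independent calls to \Bid, and passes only if all of them pass. Conditioned on the past, an iteration then produces an unjustified pass with probability at most $\delta/K$. By a union bound, the run at the right scale has no unjustified pass with probability at least $1-\delta$.

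It remains to choose the parameters.

\paragraph{General $p$.} Let $r=\lceil\sqrt p\,\rceil$, $\kappa=1+1/r$, $c=2r+2$ and $\eps=1/r$. Then $\rho=r/(2r+1)<1/2$, $\gamma\le6$ and $\Lambda\le48(r+1)$. Also $(p+1)\kappa=p+O(\sqrt p)$. For both choices of $\alpha$, the ratio $(1+\eps)\alpha$ is $p+O(\sqrt p)$.

\paragraph{The cases $p=0$ and $p=1$.} Let $\kappa=3$, $c=7/3$ and $\eps=1/1000$. Then $\rho=3/8$, $\gamma=32/5$ and $\Lambda=1.001^2\cdot224/15<14.97$. The ratio $(1+\eps)\alpha$ is less than
\begin{itemize}
\item $1.001\,(3+14.97)<18$ for monotone valuations without constraints;
\item $1.001\,(6+14.97)<21$ for monotone valuations and $p=1$;
\item $1.001\cdot2\,(6+14.97+1)<44$ for general valuations and $p=1$.
\end{itemize}
In the first case $\alpha<18$. If the configuration LP is feasible at some level $T$, then Proposition~\ref{prop:auction}, applied at scale $T/\alpha$, gives an allocation of value at least $T/\alpha$. This bounds the integrality gap.

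\paragraph{Running time.} In both parameter settings $K=O(\eps^{-1}m\log(2m/\eps))$. Apart from the calls to \Bid, an iteration needs only bipartite matching computations, so the running time is polynomial.

For monotone valuations without constraints, a bid needs only one scan of $\cN_i$: add each item that is admissible when it is scanned, and stop when $f(S)\ge\kappa$. Properties (B1)--(B3) hold as before. After a pass, submodularity gives $f(v\mid S)\le\theta_v$ for every $v\in\cN_i\setminus S$. Hence $f(O)<\kappa+\theta(O)$ for every $O\subseteq\cN_i$, and the pass is justified for $\alpha=\kappa+\Lambda$. There are $O(\log(2n))$ scales, $O(m\log(2m))$ iterations per scale and $O(n)$ queries per iteration, which gives the stated bound.\qed

\subsubsection{Proof of Theorem~\ref{thm:xos}.}

We use $\kappa=3$, $c=7/3$, $\eps=1/1000$ and $\alpha=\kappa+\Lambda<18$. Proposition~\ref{prop:auction} relies only on (B1)--(B3) and on passes being justified, so it suffices to supply a bidding procedure.

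(a) The demand oracle returns a set $D\subseteq\cN_i$ maximizing $f_i(D)-\theta(D)$; other items are excluded by giving them prohibitive prices. The XOS oracle returns a non-negative linear function $w\le f_i$ with $w(D)=f_i(D)$. Every $u\in D$ has $w_u\ge\theta_u$, since otherwise $D-u$ would be a better choice than $D$. It also has $w_u\le f_i(\{u\})<1$.

If $f_i(D)\ge\kappa$, then an inclusion-minimal subset $S\subseteq D$ with $w(S)\ge\kappa$ is a bid. Otherwise the player passes. In that case every $C\subseteq\cN_i$ satisfies $f_i(C)-\theta(C)\le f_i(D)<\kappa$, so the pass is justified. XOS functions are subadditive, so the search for the scale in Section~\ref{sec:proofs} applies unchanged.

(b) A player who has a set of size below $18$ chooses that set and needs no items, so we remove such players. For every other player, define
\[
f_i(S)=\alpha\cdot\max_{C\in\cC_i}\frac{|S\cap C|}{|C|}.
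\]
This function is XOS. Both oracles can be implemented by examining each $C\in\cC_i$ and keeping its items with $\theta_u\le\alpha/|C|$. All items are small, because $\alpha/|C|<1$. The weights $x$ show that the configuration LP is feasible at level $\alpha$. By Proposition~\ref{prop:auction} and the bids of part~(a), we obtain disjoint bundles of value at least $1$. The bundle of player $i$ therefore contains at least $|C_i|/\alpha\ge|C_i|/18$ items of some $C_i\in\cC_i$.\qed

\section{Conclusion}\label{sec:conclusion}

We showed that greedy on a subsample, placed inside an auction with rising priorities, serves every player at once. This gives a constant factor for the restricted submodular Santa Claus problem. It also gives an asymptotically optimal dependence on $p$ for non-monotone valuations under $p$-extendible constraints.

Our constant $18$ is worse than the $4+\eps$ known for linear valuations, and we do not know whether that ratio is attainable for submodular ones. We also do not know whether $p+O(\sqrt p)$ can be improved to $p+O(1)$. The square root comes from trading the spare weight $\kappa-1$ of a bid against the markup $c$. Finally, our analysis needs the players to agree on which items are big, so it leaves the unrestricted Santa Claus problem open.

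\end{document}
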